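\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\ho}{{\mathrm{hom}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SO}{\mathrm{SO}(d)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
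\DeclareMathOperator{\osc}{osc}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} #2\par\smallskip}

\title{Quantitative homogenization in nonlinear elasticity\\ for large loads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove algebraic rates of homogenization for non-convex, vectorial integral functionals whose microstructure is measurable and either periodic or random with a finite range of dependence. The energy density is only assumed to have standard $p$-growth and to be semiconcave, and the loads need not be small. The multi-cell formula converges at an algebraic rate at every strain at which the homogenized density is strongly quasiconvex. For boundary value problems, an algebraic error estimate holds if and only if the (H\"older differentiable) minimizer of the homogenized energy is non-degenerate. For traction problems the hypothesis is automatic for almost every applied stress. For composites with a common non-degenerate natural state, strong quasiconvexity holds on a set of strains of density one at the rotations. An example shows that at other strains there need be no algebraic rate.
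\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Informal summary of results}

The elastic energy of a composite with a microstructure of size $\e$ is
\[
 \int_A W(\tfrac x\e,\nabla u)\,dx,\qquad u\in W^{1,p}(A,\R^m),\quad A\subset\R^d,
\]
where $W(y,\cdot)$ is not convex. If $W$ is periodic in $y$ with cell $Y=(0,1)^d$ and has standard growth, then by Braides \cite{Br85} and M\"uller \cite{Mu87} the energy $\Gamma$-converges to $\int_AW_\ho(\nabla u)$, with
\[
 W_\ho(F)=\inf_{k\in\N}W^{(k)}_\ho(F),\qquad W_\ho^{(k)}(F):=\inf_{\varphi\in W^{1,p}_{\rm per}(kY)}\fint_{kY}W(y,F+\nabla\varphi).
\]
Messaoudi and Michaille \cite{MM94} proved the analogous result for random composites. Since the microstructure can buckle, no fixed $k$ suffices in general \cite{Mu87,GMT93}. This raises two questions: how large must $k$ be for a given accuracy, and how far are the minimizers at scale $\e$ from their limit?

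For uniformly convex or monotone problems there is a detailed theory; see \cite{AS16,AKM19,FN21,CG23}. For non-convex energies the first answers are due to Neukamm and Sch\"affner \cite{NS18,NS19}, who treat periodic composites with a regular microstructure under small loads. With Varga \cite{NSV21} they also treat random laminates at small strains. These works show that the microscopic strain stays \emph{uniformly} close to the rotations, where $W$ is convex up to a null Lagrangian. The problem is thereby reduced to a convex one. Such a reduction is not available for large loads or for rough microstructures. Nor is it available for general random composites, however small the load, because rare configurations can concentrate the strain; see the introduction of \cite{NSV21}.

In this paper we show that no such reduction is needed. \emph{Stability of the homogenized problem alone forces an algebraic rate}, whatever instabilities occur at the scale of the microstructure. Call a strain $F$ stable if $W_\ho$ is strongly quasiconvex at $F$. At every stable strain we prove
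\[
 0\le W^{(k)}_\ho(F)-W_\ho(F)\le Ck^{-\alpha},
\]
together with its counterpart for random composites, and we construct correctors (Theorem~\ref{T:cell}). For boundary value problems, non-degeneracy of the homogenized minimizer is necessary and sufficient for an algebraic error estimate of the type obtained in \cite{NS18} (Theorem~\ref{T:error}).

We then show that stability is common. Under a homogeneous dead load it holds for almost every applied stress, of any size, so that the error estimate becomes unconditional (Theorem~\ref{T:load}). If the constituents share a non-degenerate natural state, it holds on a set of strains of density one at $\SO$, with no assumption on the geometry of the phases (Theorem~\ref{T:small}). To our knowledge these are the first algebraic rates for non-convex vectorial homogenization that do not rest on a reduction to a convex problem.

\subsection{Assumptions and main results}

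Throughout, $d\ge2$, $m\geq1$, $p\ge2$ and $K\ge1$.

\begin{definition}
We denote by $\mathcal W(p,K)$ the class of continuous $W:\R^{m\times d}\to\R$ such that, for all $F,G$,
\begin{itemize}
\item[(W1)] $K^{-1}|F|^p-K\le W(F)\le K(1+|F|^p)$;
\item[(W2)] $W(F+G)+W(F-G)-2W(F)\le K(1+|F|+|G|)^{p-2}|G|^2$.
\end{itemize}
\end{definition}

Condition (W2) bounds $D^2W$ from above only. Examples are $\dist^2(\cdot,\SO)+\dist^p(\cdot,\SO)$, the St.~Venant--Kirchhoff energy, and multi-well energies given as minima of such functions.

\begin{assumption}\label{A}
Let $(\Omega,\PP)$ be a standard probability space with a measure-preserving action $(\vartheta_z)_{z\in\Z^d}$. The function $W:\Omega\times\R^d\times\R^{m\times d}\to\R$ is measurable, and:
\begin{enumerate}[(i)]
\item $W(\omega,y,\cdot)\in\mathcal W(p,K)$ and $W(\vartheta_z\omega,y,\cdot)=W(\omega,y+z,\cdot)$.
\item Let $\mathcal F(U)$ be generated by the variables $\int_{B}W(\cdot,y,F)\,dy$, where $B\subset U$ is a bounded Borel set and $F\in\R^{m\times d}$. Then $\mathcal F(U)$ and $\mathcal F(U')$ are independent whenever $\dist(U,U')\ge1$.
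\end{enumerate}
\end{assumption}

Periodic composites are the case in which $\Omega$ is a point. We omit $\omega$ from the notation. For a cube $Q$ we set
\[
 \nu(Q,F):=\inf_{\varphi\in W^{1,p}_0(Q)}\fint_QW(y,F+\nabla\varphi),\qquad
 W_\ho(F):=\inf_{k\in\N}\E\,\nu(kY,F)=\lim_{k\to\infty}\E\,\nu(kY,F).
\]
This is the density of the $\Gamma$-limit; in particular it is quasiconvex. In the periodic case $W_\ho\le W_\ho^{(k)}\le\nu(kY,\cdot)$. Random errors are measured in the norm $\|X\|_{\psi_2}:=\inf\{c>0:\E\exp(X^2/c^2)\le2\}$.

\paragraph{Convergence of the multi-cell formula.}

\begin{definition}
Let $\lambda>0$. A matrix $F$ is \emph{$\lambda$-stable} if
\[
 \int_YW_\ho(F+\nabla\varphi)\ge W_\ho(F)+\lambda\int_Y|\nabla\varphi|^2\qquad\text{for all }\varphi\in W^{1,p}_0(Y).
\]
It is \emph{stable} if it is $\lambda$-stable for some $\lambda>0$.
\end{definition}

\begin{theorem}\label{T:cell}
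Let Assumption~\ref{A} hold and let $F$ be $\lambda$-stable. There are $\alpha,C>0$, depending only on $d,m,p,K,\lambda$ and an upper bound for $|F|$, with the following properties.
\begin{enumerate}[(a)]
\item (Rate). For all $k\in\N$,
\[
 \|\nu(kY,F)-W_\ho(F)\|_{\psi_2}\le Ck^{-\alpha}.
\]
In the periodic case, $0\le W^{(k)}_\ho(F)-W_\ho(F)\le Ck^{-\alpha}$.
\item (Corrector). Suppose in addition that $W(y,\cdot)$ is quasiconvex. On an extension of the probability space there is a random $\phi\in W^{1,p}_{\rm loc}(\R^d)$ such that $(W,\nabla\phi)$ is $\Z^d$-stationary,
\[
 W_\ho(F)=\E\int_YW(y,F+\nabla\phi),\qquad\text{and}\qquad \E\inf_{c\in\R^m}\fint_{RY}|\phi-c|^p\le CR^{p-\alpha}\quad\text{for }R\ge1.
\]
\end{enumerate}
\end{theorem}

We outline the proof. Take an almost minimizer, and let $T_j$ measure the fluctuations of its gradient at wavelengths of more than $2^j$ cells. We \emph{cut} it at this scale, that is, we modify it so that it agrees with a piecewise affine function on the boundaries of a family of cubes. By (W2) and almost minimality, the cost is \emph{quadratic} in the modification. It involves only the wavelengths up to $2^j$, and is essentially $T_{j-1}-T_j$. After the cut, the energy in each cube is bounded below by $W_\ho$, up to a random error. By stability, the total energy then exceeds the minimum by a multiple of $T_j$. Thus
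\[
 T_j\le C(T_{j-1}-T_j)+\text{small errors},
\]
and $T_j$ decays geometrically.

The last step is Widman's hole-filling \cite{Wi71}, applied in the scale variable. The idea of bounding a homogenization error by its own increment between scales comes from the work of Armstrong and Smart \cite{AS16} on convex functionals, which also uses a patching construction. Their argument needs uniform convexity of $W$, whereas ours takes all coercivity from $W_\ho$ at the single matrix $F$. The compactness argument in (b) is in the spirit of the construction of correctors at extreme points by Cardaliaguet and Souganidis \cite{CS17}.

\paragraph{Homogenization error.}
Let $A\subset\R^d$ be a bounded Lipschitz domain and let $\cL:L^1(A,\R^m)\to\R$ be Lipschitz, for instance $\cL(u)=-\int_Af\cdot u$ with $f\in L^\infty(A)$. Set
\[
 \I_\e(u):=\int_AW(\tfrac x\e,\nabla u)+\cL(u),\qquad \I_\ho(u):=\int_AW_\ho(\nabla u)+\cL(u).
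\]
For a field $\xi$ on $A$, extended by zero, we write $(\xi)_r(x):=\fint_{B(x,r)}\xi$.

\begin{theorem}\label{T:error}
Let Assumption~\ref{A} hold. Let $u_0\in C^{1,\gamma}(\overline A)$ with $0<\gamma\le1$, and set $\mathcal A:=u_0+W^{1,p}_0(A)$. Suppose that, for some $\lambda>0$,
\begin{equation}\label{stab}
 \I_\ho(v)\ge\I_\ho(u_0)+\lambda\|\nabla v-\nabla u_0\|^2_{L^2(A)}\qquad\text{for all }v\in\mathcal A.
\end{equation}
Then there are $\alpha,C>0$ and random variables $\mathcal X_\e$ with $\|\mathcal X_\e\|_{\psi_2}\le C$ such that, for all $\e\in(0,1)$ and $u\in\mathcal A$,
\begin{align}
 \Big|\inf_{\mathcal A}\I_\e-\I_\ho(u_0)\Big|&\le\mathcal X_\e\,\e^\alpha,\label{err1}\\
 \|u-u_0\|^2_{L^2(A)}+\|(\nabla u-\nabla u_0)_{\sqrt\e}\|^2_{L^2(A)}&\le\mathcal X_\e\,\e^\alpha+C\Big(\I_\e(u)-\inf_{\mathcal A}\I_\e\Big).\label{err2}
\end{align}
Conversely, \eqref{err2} implies \eqref{stab} with $\lambda=1/C$.
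\end{theorem}

\begin{remark}
Local minimizers are covered as well. If \eqref{stab} holds only for $\|v-u_0\|_{L^1}\le2r$, add $\Lambda(\|v-u_0\|_{L^1}-r)_+$ to $\cL(v)$. For large $\Lambda$, coercivity gives \eqref{stab} for all $v$, with a smaller $\lambda$. The energies are unchanged near $u_0$.
\end{remark}

\paragraph{Abundance of stable strains.}
The next two results make no hypothesis on $W_\ho$. The first concerns a body with a free boundary, loaded by a homogeneous dead stress $\Sigma$ and possibly by a pressure.

\begin{theorem}[Almost every load]\label{T:load}
Let Assumption~\ref{A} hold. Let $P=0$, or let $m=d<p$ and $P=\pi\det$ with $\pi\in\R$. For almost every $\Sigma\in\R^{m\times d}$, the function $G\mapsto W_\ho(G)-\Sigma\cdot G-P(G)$ has a unique minimizer $F$, and $F$ is stable. Moreover, on every bounded Lipschitz domain $A$, the energy
\[
 \I_\e(u):=\int_AW(\tfrac x\e,\nabla u)-\Sigma\cdot\nabla u-P(\nabla u)
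\]
and its homogenized counterpart satisfy \eqref{err1} and \eqref{err2} with $\mathcal A:=W^{1,p}(A)$ and $u_0(x):=Fx+c$, where $c=\fint_A(u-Fx)$.
\end{theorem}

The second concerns the small-strain regime of \cite{NS18,NS19,NSV21}, now for arbitrary microstructures. Let $U_r:=\{F:\dist(F,\SO)<r\}$.

\begin{theorem}[Most small strains]\label{T:small}
Let Assumption~\ref{A} hold with $m=d$. Suppose that $W(y,\cdot)$ is frame indifferent and that
\[
 W(y,\Id)=0,\qquad W(y,\cdot)\ge K^{-1}\dist^2(\cdot,\SO),\qquad\|W(y,\cdot)\|_{C^3(U_{1/K})}\le K.
\]
Then there is $\lambda=\lambda(d,K)>0$ such that
\[
 \lim_{r\to0}\frac{|\{F\in U_r: F\text{ is $\lambda$-stable}\}|}{|U_r|}=1 .
\]
\end{theorem}

\begin{remark}
We note what is not proved. The exponent $\alpha$ is small, depends on $\lambda$, and is not claimed to be optimal. Condition (W1) excludes blow-up of $W$ as $\det F\to0$. In the regime of \cite{NS18} no upper bound on $W$ is needed, and the estimate there is sharper, since it controls the two-scale expansion in $H^1$. We control the gradient only after averaging, as the microscopic pattern need not be unique. Finally, Theorem~\ref{T:small} does not assert that \emph{every} strain near $\SO$ is stable.
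\end{remark}

\subsection{Two examples}

Stability cannot be dropped from Theorem~\ref{T:cell}, and it does not imply the single-cell formula.

\begin{proposition}\label{P:ex}
There are periodic densities satisfying Assumption~\ref{A} with $d=p=2$ for which, respectively,
\begin{enumerate}[(a)]
\item $W_\ho^{(k)}(0)-W_\ho(0)\ge\exp(-C\sqrt{\log k})$ for all large $k$;
\item $W_\ho(F)<\inf_G W_\ho^{(1)}(G)$ for some stable $F$.
\end{enumerate}
\end{proposition}

Part (a) transfers to composites the sub-algebraic scaling of the Tartar square, for which we refer to R\"uland and Tribuzio \cite{RT22}; see also \cite{Ma26}. Its proof is a real-space form of their bootstrap argument.

\subsection{Organization of the paper}

Section~\ref{S:pre} contains a priori and concentration estimates. Section~\ref{S:cut} develops the cutting construction, and Section~\ref{S:decay} proves the central decay estimate. Theorem~\ref{T:cell} is deduced in Section~\ref{S:cell}, and Theorems~\ref{T:error} and~\ref{T:load} in Section~\ref{S:error}. Section~\ref{S:small} treats small strains and Section~\ref{S:ex} the examples.

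\subsection*{Notation}
\begin{itemize}
\item A \emph{lattice cube} is a set $z+kY$ with $z\in\Z^d$ and $k\in\N$. For a cube denoted by $Q$, we write $aQ$ for its concentric dilate.
\item $A_t:=\{x\in A:\dist(x,\partial A)>t\}$, and $H(G):=|G|^2+|G|^p$.
\item The constants $c,C>0$, and those hidden in $\lesssim$, depend only on $d,m,p,K,A,\gamma,\lambda$ and on upper bounds for $\|\nabla u_0\|_{C^{0,\gamma}}$ and the Lipschitz constant of $\cL$.
\end{itemize}

\section{Almost minimizers and cell energies}\label{S:pre}

We treat two kinds of boundary conditions together. The admissible class is $u_0+\cV$, where either
\begin{itemize}
\item[(D)] $\cV=W_0^{1,p}(A)$, $u_0\in C^{1,\gamma}(\overline A)$, and $\cL$ is Lipschitz on $L^1(A)$; or
\item[(N)] $\cV=W^{1,p}(A)$, $u_0(x)=Fx$, and $\cL=0$.
\end{itemize}
By (W1) and (W2), for $R\geq1$ the function $W(y,G)-CR^{p-2}|G|^2$ is concave and of size $\lesssim R^p$ on $\{|G|\le R\}$. Hence
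\begin{equation}\label{lip}
 |W(y,F)-W(y,G)|\lesssim(1+|F|+|G|)^{p-1}|F-G|.
\end{equation}
Testing with almost minimizers and using H\"older's inequality, we see that $\nu(Q,\cdot)$ and $W_\ho$ inherit (W1), (W2) and \eqref{lip}, with other constants.

\begin{lemma}\label{L:apriori}
Let $V$ be a Carath\'eodory integrand satisfying (W1), and let $J(u):=\int_AV(x,\nabla u)+\cL(u)$. For $w\in\cV$ set $g:=J(u_0+w)-\inf_{u_0+\cV}J$. There are constants $\sigma,C>0$ such that:
\begin{enumerate}[(a)]
\item $\|\nabla w\|^p_{L^p}\lesssim\min\{1,\|\nabla w\|_{L^2}^2\}+g$.
\item $\int_{\{|\nabla w|>t\}}|\nabla w|^p\lesssim t^{-\sigma}+g$ for all $t\ge1$.
\item For any family of cubes $Q$ from a grid of mesh $r$ with $2Q\subset A$,
\[
 \sum_Q\Big(\int_Q|\nabla w|^p-C|Q|\Big)_+\lesssim\sum_Qr^{-p}\inf_c\int_{2Q}|w-c|^p+g .
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:conc}
There is $\theta\in(0,\frac14]$ such that, for every lattice cube $Q$ of side $k$,
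\[
 Z(Q):=\sup_{|F|\le k}\frac{|\nu(Q,F)-\E\,\nu(Q,F)|}{1+|F|^p}\qquad\text{satisfies}\qquad\|Z(Q)\|_{\psi_2}\lesssim k^{-\theta}.
\]
\end{lemma}

Parts (b) and (c) of Lemma~\ref{L:apriori} are versions of the Meyers and Caccioppoli estimates. The use of truncation for (b) goes back to Lewis \cite{Le93}.

\begin{proof}[Proof of Lemma~\ref{L:apriori}]
Let $u:=u_0+w$ and $\varphi\in\cV$. We have $J(u)\le J(u+\varphi)+g$ and $|\cL(u+\varphi)-\cL(u)|\lesssim\|\nabla\varphi\|_{L^1}$, and $\nabla\varphi=0$ a.e.\ on $\{\varphi=0\}$. So (W1) and Young's inequality give
\begin{equation}\label{qmin}
 \int_{\{\varphi\ne0\}}\Big(|\nabla w|^p-C_0\big(1+|\nabla w+\nabla\varphi|^p\big)\Big)\le C_0\,g .
\end{equation}

\step{1}{Proof of (a) and (b).}
The choice $\varphi=-w$ gives $\|\nabla w\|_{L^p}^p\lesssim1+g$. Let $\Phi(t):=\int_{\{|\nabla w|>t\}}|\nabla w|^p$. The choice $\varphi=w^t-w$, with $w^t$ from Lemma~\ref{L:trunc}, gives
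\[
 \Phi(C_1t)\lesssim t^{p-1}\int_{\{|\nabla w|>t\}}|\nabla w|+g\qquad(t\ge1).
\]
For $t=1$ this completes (a). For $L\ge C_1$ it implies
\[
 \Phi(Lt)\lesssim\Phi(t)-\Phi(Lt)+L^{1-p}\Phi(Lt)+g.
\]
For a fixed large $L$ we obtain $\Phi(Lt)\le\kappa\Phi(t)+Cg$ with $\kappa<1$. Iteration yields (b).

\step{2}{Proof of (c).}
For open $U\subset A$, let $g(U)\ge0$ be the supremum of the left-hand side of \eqref{qmin} over $\varphi\in W^{1,p}_0(U)$. Then $\sum g(U)\le C_0g$ for every disjoint family of sets, and therefore $\sum_Qg(2Q)\lesssim g$. Let $1\le a<b\le2$, let $\zeta$ be a cut-off function between $aQ$ and $bQ$, and take $\varphi=-\zeta(w-c)$. Then
\[
 \int_{aQ}|\nabla w|^p\lesssim\int_{bQ\setminus aQ}|\nabla w|^p+\frac1{(b-a)^pr^p}\int_{2Q}|w-c|^p+|Q|+g(2Q).
\]
Hole-filling and the iteration lemma \cite[Lemma~6.1]{Gi03} remove the first term on the right. Summing over $Q$ gives (c).
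\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:conc}]
Fix $F$. The integrand $V(y,G):=(1+|F|)^{-p}W(y,F+(1+|F|)G)$ satisfies (W1) with a constant independent of $F$. Let $t:=k^{1/(8p)}$, and fix a countable dense set of piecewise affine functions in $W^{1,p}_0(Q)$. Let $\mathcal D$ consist of those members $\varphi$ for which
\[
 \fint_Q|\nabla\varphi|^p\,1_{\{|\nabla\varphi|>t\}}\le Ct^{-\sigma}.
\]
The set $\mathcal D$ is deterministic. By Lemma~\ref{L:apriori}(b), rescaled from $Y$ to $Q$, it contains a minimizing sequence for $\fint_QV(y,\nabla\varphi)$.

Choose cubes $B_1,\dots,B_n\subset Q$ of side $\sqrt k$, at mutual distance at least $1$, which cover all but a fraction $Ck^{-1/2}$ of $Q$. Set
\[
 \hat\nu:=\inf_{\varphi\in\mathcal D}\frac1{|Q|}\sum_{l=1}^nX_l(\varphi),\qquad X_l(\varphi):=\int_{B_l\cap\{|\nabla\varphi|\le t\}}V(y,\nabla\varphi).
\]
Then $|\hat\nu-(1+|F|)^{-p}\nu(Q,F)|\lesssim t^{-\sigma}+t^pk^{-1/2}\lesssim k^{-\theta}$, where $\theta:=\min\{\frac\sigma{8p},\frac14\}$. The sequences $X_1,\dots,X_n$ are independent, and changing one of them changes $\hat\nu$ by at most $Ct^pk^{-d/2}$. Since $n\le k^{d/2}$ and $t^{2p}k^{-d/2}\le k^{-3/4}$, McDiarmid's bounded differences inequality gives
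\[
 \PP\big[|\hat\nu-\E\hat\nu|>s\big]\le2\exp(-cs^2k^{3/4}).
\]
We apply this on a $k^{-1}$-net of $\{|F|\le k\}$ and use \eqref{lip}. This gives
\[
 \PP\big[Z(Q)>C(k^{-\theta}+s)\big]\lesssim k^{2md}\exp(-cs^2k^{3/4})\qquad\text{for all }s>0,
\]
which implies the claim.
\end{proof}

\section{Cutting an almost minimizer}\label{S:cut}

In this section and the next we fix a realization of $W$, a number $\e\in(0,1)$, and $u=u_0+w$ with $w\in\cV$ and
\[
 g:=\I_\e(u)-\inf\I_\e\le1.
\]
All infima of $\I_\e$ are taken over $u_0+\cV$.

Let $\rho$ be a smooth, even probability density that is supported in the unit ball and positive on $\overline B(0,\frac12)$. For $j\ge0$ set $r_j:=2^j\e$, $s_j:=d\,r_j$ and $\rho_j:=r_j^{-d}\rho(\cdot/r_j)$. On $\R^d$ we define
\[
 w_0:=1_Aw,\qquad\xi_0:=1_A\nabla w,\qquad w_{j+1}:=\rho_j*w_j,\qquad\xi_{j+1}:=\rho_j*\xi_j .
\]
Since $\sum_{i<j}r_i<r_j$, both $w_j$ and $\xi_j$ vanish at distance more than $r_j$ from $A$, and $\xi_j=\nabla w_j$ on $A_{r_j}$. In case (D) the last identity holds on $\R^d$. With $q:=2^{-1/4}$ we set
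\[
 T_j:=\int_{\R^d}H(\xi_j),\qquad\tau_j:=T_j-T_{j+1},\qquad S_j:=\sum_{i=0}^jq^{j-i}T_i,\qquad D_j:=\sum_{i=1}^jq^{j-i}\tau_{i-1}.
\]
Jensen's inequality gives $\tau_j\ge0$, and Lemma~\ref{L:apriori}(a) gives $S_j\lesssim T_0\lesssim1$. Moreover, for $j\geq1$,
\begin{equation}\label{alg}
 T_j=S_j-qS_{j-1},\qquad D_j=S_{j-1}-S_j+q^jT_0 .
\end{equation}

We choose $M=M(A)\ge2d$ such that, whenever $r_j\le1$ and $x\in\R^d\setminus A_{5s_j}$, the ball $B(x,Mr_j)$ contains a point at distance more than $r_j$ from $A$. This is possible because $A$ is a bounded Lipschitz domain. The oscillation at scale $r_j$ is measured by
\[
 a_j(x):=r_j\sup_{B(x,Mr_j)}|\nabla\xi_j|\qquad(j\ge1).
\]

\begin{lemma}\label{L:scales}
Let $j\ge1$ and $r_j\le1$.
\begin{enumerate}[(a)]
\item $\int_{\R^d}H(a_j)\lesssim\tau_{j-1}$.
\item If $x\in\R^d\setminus A_{5s_j}$, then $|\xi_j|\lesssim a_j(x)$ on $B(x,Mr_j)$. In case (D), also $|w_j|\lesssim r_ja_j(x)$ on this ball.
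\item $\|w_0-w_j\|_{L^p(A_{r_j})}^p\lesssim r_j^pS_j$. In case (D) the same holds with $\R^d$ in place of $A_{r_j}$.
\end{enumerate}
\end{lemma}

The cost of modifying $u$ is expressed by
\[
 \cR(b):=\int_A(1+|\nabla w|)^{p-2}|b|^2+|b|^p .
\]

\begin{lemma}\label{L:cost}
\leavevmode
\begin{enumerate}[(a)]
\item For every $v\in W_0^{1,p}(A)$,
\[
 \I_\e(u+v)\le\inf\I_\e+2g+C\cR(\nabla v)+C\|v\|_{L^1}.
\]
The last term can be omitted if $\cL=0$.
\item Let $j\ge1$ and $r_j\le1$. Let $a,b\geq0$ be functions such that $b$ vanishes outside $A_{3s_j}$ and $b(x)\le a(x')$ whenever $|x-x'|\le s_j$. Then, for every $\delta>0$,
\[
 \cR(b)\le\delta(S_j+g)+C_\delta\int_{\R^d}H(a).
\]
\end{enumerate}
\end{lemma}

The main result of this section removes the short wavelengths of $w$ on a skeleton.

\begin{lemma}[Cutting]\label{L:cut}
Let $j\ge1$ and $r_j\le1$. Let $(\Gamma_z)$ be a finite family of non-empty closed subsets of $\R^d$, and write $\langle\cdot\rangle$ for the average over $z$. Suppose that
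\begin{equation}\label{thin}
 \big\langle1_{\{\dist(x,\Gamma_z)<r_i\}}\big\rangle\lesssim2^{-(j-i)/2}\qquad\text{for all }x\in\R^d\text{ and }0\le i<j.
\end{equation}
Then there are $v_z\in W^{1,p}_0(A)$ with $\|v_z\|_{L^1}\lesssim r_j$ such that
\begin{equation}\label{cut1}
 w+v_z-w_j\in W_0^{1,p}(Q)\qquad\text{for every cube }Q\subset A_{4s_j}\text{ with }\partial Q\subset\Gamma_z,
\end{equation}
and, for every $\delta>0$,
\begin{equation}\label{cut2}
 \langle\cR(\nabla v_z)\rangle\le\delta(S_j+g)+C_\delta(D_j+q^j).
\end{equation}
\end{lemma}

From now on $\eta$ denotes a cut-off function with $1_{A_{4s_j}}\le\eta\le1_{A_{3s_j}}$ and $|\nabla\eta|\le1/s_j$.

\begin{proof}[Proof of Lemma~\ref{L:scales}]
(a) Since $p\ge2$, we have $H(G')-H(G)-DH(G)[G'-G]\ge cH(G'-G)$. With $i:=j-1$ this gives
\[
 \iint\rho_i(h')\,H\big(\xi_i(x-h')-\xi_{j}(x)\big)\,dh'\,dx\lesssim\tau_i .
\]
Let $|h|\le r_i/4$. We compare both $\xi_i(x-h'+h)$ and $\xi_i(x-h')$ with $\xi_j(x)$, and average over $|h'|\le r_i/4$. This yields $\int H(\xi_i(\cdot+h)-\xi_i)\lesssim\tau_i$. By subdividing $h$, the same bound holds for $|h|\le(M+1)r_j$. Since $\nabla\xi_j=\nabla\rho_i*\xi_i$ and $\int\nabla\rho_i=0$,
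\[
 a_j(x)\lesssim\fint_{|h|\le(M+1)r_j}|\xi_i(x+h)-\xi_i(x)|\,dh .
\]
Now (a) follows from Jensen's inequality.

(b) The ball contains a point at which $\xi_j$ and $w_j$ vanish. Integrate from this point.

(c) We have
\begin{equation}\label{incr}
 \|w_i-w_{i+1}\|_{L^p(A_{r_{i+1}})}\le r_i\|\xi_i\|_{L^p}\le r_iT_i^{1/p},
\end{equation}
and in case (D) the norm may be taken over $\R^d$. Summing over $i<j$, we obtain the bound $Cr_j^p\sum_{i<j}2^{i-j}T_i\le Cr_j^pS_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:cost}]
(a) By (W2),
\[
 \I_\e(u+v)+\I_\e(u-v)-2\I_\e(u)\lesssim\cR(\nabla v)+\|v\|_{L^1},
\]
where the last term comes from $\cL$. It remains to use $\I_\e(u-v)\ge\inf\I_\e$.

(b) Consider the cubes $Q$ of a grid of mesh $r_j$ that meet $A_{3s_j}$. They satisfy $2Q\subset A_{r_j}$. Set $e_Q:=(\fint_Q|\nabla w|^p-C)_+$. By Lemma~\ref{L:apriori}(c), Poincar\'e's inequality for $w_j$ on $2Q$, and Lemma~\ref{L:scales}(c),
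\[
 \sum_Q|Q|e_Q\lesssim\|\xi_j\|^p_{L^p}+r_j^{-p}\|w-w_j\|^p_{L^p(A_{r_j})}+g\lesssim S_j+g .
\]
On $Q$ we have $b\le a_Q:=\inf_Qa$. H\"older's inequality gives
\[
 \cR(b)\lesssim\sum_Q|Q|\Big(H(a_Q)+e_Q^{(p-2)/p}a_Q^2\Big),
\]
and Young's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:cut}]
Set
\[
 v_z:=-\eta\sum_{i=0}^{j-1}\zeta_i\,(w_i-w_{i+1}),\qquad\zeta_i:=\big(1-\dist(\cdot,\Gamma_z)/r_i\big)_+ .
\]
The bound on $\|v_z\|_{L^1}$ follows from \eqref{incr}. On $A_{4s_j}$ we have $w+v_z-w_j=\sum_{i<j}(1-\zeta_i)(w_i-w_{i+1})$, and $1-\zeta_i$ vanishes on $\Gamma_z$. This proves \eqref{cut1}. Next,
\[
 |\nabla v_z|\lesssim\sum_{i<j}b_i\,1_{\{\dist(\cdot,\Gamma_z)<r_i\}},\qquad b_i:=1_{A_{3s_j}}\Big(|\xi_i-\xi_{i+1}|+\frac{|w_i-w_{i+1}|}{r_i}\Big),
\]
and $b_i$ does not depend on $z$. For $n\in\{2,p\}$, H\"older's inequality gives $|\sum_{i<j}t_i|^n\lesssim\sum_{i<j}2^{(j-i)/8}|t_i|^n$. Together with \eqref{thin} this yields
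\[
 \langle\cR(\nabla v_z)\rangle\lesssim\sum_{i<j}2^{-3(j-i)/8}\,\cR(b_i).
\]
By \eqref{incr}, $\|b_0\|_{L^p}\lesssim1$, and so $\cR(b_0)\lesssim1$. For $i\ge1$, Taylor's formula and the evenness of $\rho$ give
\[
 b_i(x)\lesssim r_i\sup_{B(x,r_i)}|\nabla\xi_i|\le a_i(x')\qquad\text{whenever }|x-x'|\le s_i.
\]
Thus $\cR(b_i)\le\delta(S_i+g)+C_\delta\tau_{i-1}$ by Lemmas~\ref{L:cost}(b) and~\ref{L:scales}(a). Since $S_i\le2^{(j-i)/4}S_j$, summation gives \eqref{cut2} after renaming $\delta$.
\end{proof}

\section{Decay of long-wavelength oscillations}\label{S:decay}

We keep the setting of Section~\ref{S:cut} and add stability. In case (D) we assume \eqref{stab}. In case (N) we assume
\begin{equation}\label{stabN}
 W_\ho(G)\ge W_\ho(F)+\lambda|G-F|^2\qquad\text{for all }G.
\end{equation}
Let $\Delta:=\inf\I_\e-\I_\ho(u_0)$, with positive and negative parts $\Delta_\pm$.

\begin{proposition}\label{P:decay}
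There are a constant $\beta\in(0,\frac14)$ and a random variable $\mathcal Y_\e$ with $\|\mathcal Y_\e\|_{\psi_2}\lesssim1$, neither depending on $u$, such that for all $j\ge1$ with $r_j\le1$,
\[
 S_j+\Delta_-\lesssim\mathcal Y_\e2^{-\beta j}+r_j^\gamma+g+\Delta_+ .
\]
\end{proposition}

\begin{proof}
In Steps 1--4 we fix $j$ and write $s:=s_j$.

\step{1}{The skeleton.}
Continuous piecewise affine functions require simplices, while the lower bound by $W_\ho$ requires lattice cubes. We therefore fill simplices with cubes.

Let $z$ range over $\e\{0,\dots,2^j-1\}^d$. For $l\le j$ let $\mathcal G_l$ be the grid of cubes $z+r_l(n+Y)$, $n\in\Z^d$. The hyperplanes
\[
 (x-z)_a\in r_j\Z,\qquad(x-z)_a-(x-z)_b\in r_j\Z\qquad(1\leq a,b\leq d,\ a\ne b)
\]
divide each cube of $\mathcal G_j$ into $d!$ congruent simplices. Let $\mathcal Q_z$ consist of the maximal cubes in $\bigcup_{j/2\le l\le j}\mathcal G_l$ that lie in a single simplex. Let $\Gamma_z$ be the complement of their union. Then $\Gamma_z$ occupies a fraction $\lesssim2^{-j/2}$ of each simplex. For $Q\in\mathcal Q_z$, the set $Q/\e$ is a lattice cube of side at least $2^{j/2}$.

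To verify \eqref{thin}, let $l:=\lceil(i+j)/2\rceil$. Suppose that $x$ has distance more than $s_l$ from the hyperplanes and distance at least $r_i$ from the faces of $\mathcal G_l$. Then the cube of $\mathcal G_l$ containing $x$ lies in a member of $\mathcal Q_z$, so $\dist(x,\Gamma_z)\ge r_i$. The fraction of $z$ for which one of the two conditions fails is $\lesssim r_l/r_j+r_i/r_l\lesssim2^{-(j-i)/2}$.

We define
\[
 \mathcal Z_j:=\Big\langle\sum_{Q\in\mathcal Q_z,\ Q\subset A}|Q|\,Z(Q/\e)\Big\rangle,\qquad\mathcal Y_\e:=1+\sum_{i\ge1}2^{\theta i/4}\mathcal Z_i .
\]
By Lemma~\ref{L:conc}, $\|\mathcal Z_i\|_{\psi_2}\lesssim2^{-\theta i/2}$, and hence $\|\mathcal Y_\e\|_{\psi_2}\lesssim1$.

\step{2}{The competitor and its cost.}
Let $\Pi$ denote affine interpolation at the vertices of the simplices. The simplices meeting $A_{3s}$ lie in $A_{2s}$. Thus, at a.e.\ $x\in A_{3s}$,
\begin{equation}\label{interp}
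\begin{aligned}
 |\nabla\Pi w_j-\xi_j|+r_j^{-1}|\Pi w_j-w_j|&\lesssim r_j\sup_{B(x,s)}|\nabla\xi_j|\le\inf_{B(x,s)}a_j,\\
 |\nabla\Pi u_0-\nabla u_0|+r_j^{-1}|\Pi u_0-u_0|&\lesssim r_j^\gamma .
\end{aligned}
\end{equation}
With $v_z$ from Lemma~\ref{L:cut}, set
\[
 \bar u:=\Pi(u_0+w_j),\qquad\tilde u:=u+v_z+\eta\,(\bar u-u_0-w_j).
\]
Let $A'$ be the union of the simplices contained in $A_{4s}$, so that $A_{5s}\subset A'$. By \eqref{cut1},
\begin{equation}\label{affine}
 \tilde u-\bar u\in W^{1,p}_0(Q)\ \text{ and $\bar u$ is affine on $Q$,}\qquad\text{for all }Q\in\mathcal Q_z\text{ with }Q\subset A'.
\end{equation}
We have $\|\tilde u-u\|_{L^1}\lesssim r_j$. We apply Lemma~\ref{L:cost}(a) with $v=\tilde u-u$. The contribution of $v_z$ is bounded by \eqref{cut2}. That of the interpolation error is bounded by \eqref{interp}, Lemma~\ref{L:cost}(b) and Lemma~\ref{L:scales}(a). Since $\tau_{j-1}\le D_j$, we obtain for every $\delta>0$
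\begin{equation}\label{upper}
 \langle\I_\e(\tilde u)\rangle\le\inf\I_\e+\delta S_j+C_\delta\big(D_j+q^j+r_j^\gamma+g\big).
\end{equation}

\step{3}{Passage to $W_\ho$.}
We claim that there is a constant $\beta'\in(0,\frac14)$ such that
\begin{equation}\label{tohom}
 \Big\langle\int_{A'}W_\ho(\nabla\bar u)-\int_AW(\tfrac x\e,\nabla\tilde u)\Big\rangle\lesssim E_j:=\mathcal Y_\e2^{-\beta'j}+r_j^\gamma+g .
\end{equation}
Let $t:=2^{\theta j/(8p)}\le2^{j/2}$. Call a cube as in \eqref{affine} good if $|\nabla\bar u|\le t$ on it. By stationarity $\E\,\nu(Q/\e,\cdot)\ge W_\ho$. So for good cubes
\[
 \fint_QW(\tfrac x\e,\nabla\tilde u)\ge\nu(Q/\e,\nabla\bar u)\ge W_\ho(\nabla\bar u)-2t^pZ(Q/\e).
\]
The good cubes therefore contribute at most $2t^p\mathcal Z_j\le2\mathcal Y_\e2^{-\theta j/8}$ to \eqref{tohom}.

On the rest of $A$ we use only (W1). The set $A\setminus A'$ contributes $\lesssim r_j$. The set $A'\cap\Gamma_z$ contributes $\lesssim2^{-j/2}$, because $\nabla\bar u$ is constant on each simplex and bounded in $L^p(A')$. For the remaining cubes it suffices to show
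\begin{equation}\label{tail}
 \int_{A'\cap\{|\nabla\bar u|>t\}}|\nabla\bar u|^p\lesssim t^{-\sigma}+g .
\end{equation}
The kernel $\rho_0*\dots*\rho_{j-1}$ is bounded by $Cr_j^{-d}$ and supported in $B(0,r_j)$. Hence $|\nabla\bar u(x)|\le C_*(1+\fint_{B(x,2s)}|\xi_0|)$ on $A'$. If $t<4C_*$, then \eqref{tail} is trivial. Otherwise, at points where $|\nabla\bar u(x)|>t$,
\[
 |\nabla\bar u(x)|\le4C_*\fint_{B(x,2s)}\Big(|\xi_0|-\frac t{4C_*}\Big)_+ .
\]
Now Jensen's inequality and Lemma~\ref{L:apriori}(b) give \eqref{tail}.

\step{4}{Use of stability.}
We claim that, for every $z$,
\begin{equation}\label{lower}
 \I_\ho(u_0)+c_0T_j\le\int_{A'}W_\ho(\nabla\bar u)+\cL(\tilde u)+C(\tau_{j-1}+r_j^\gamma)
\end{equation}
with a constant $c_0>0$. By \eqref{lip} and \eqref{interp}, we may replace $\nabla\bar u$ by $\nabla u_0+\nabla\Pi w_j$ at a cost $\lesssim r_j^\gamma$.

In case (D), set $\ell:=\eta\,\Pi w_j\in W_0^{1,p}(A)$. By \eqref{interp} and Lemma~\ref{L:scales}(b),
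\[
 |\nabla\ell-\xi_j|+r_j^{-1}|\ell-w_j|\lesssim a_j\ \text{ on }\R^d,\qquad|\nabla\ell|\lesssim a_j\ \text{ on }A\setminus A'.
\]
By Lemma~\ref{L:scales}(a) and (c) it follows that
\[
 T_j\lesssim\int_AH(\nabla\ell)+\tau_{j-1},\qquad\int_{A\setminus A'}W_\ho(\nabla u_0+\nabla\ell)\lesssim r_j+\tau_{j-1},\qquad\|\tilde u-u_0-\ell\|_{L^1(A)}\lesssim r_j .
\]
Moreover, \eqref{stab} and Lemma~\ref{L:apriori}(a), applied to $J=\I_\ho$, give
\[
 \int_AH(\nabla\ell)\lesssim\I_\ho(u_0+\ell)-\I_\ho(u_0).
\]
Since $\ell=\Pi w_j$ on $A'$, these four estimates prove \eqref{lower}.

In case (N), \eqref{stabN} and (W1) give $W_\ho(F+G)\ge W_\ho(F)+cH(G)$. We integrate this over $A'$ with $G=\nabla\Pi w_j$. Then \eqref{lower} follows from $|A\setminus A'|\lesssim r_j$ and from $T_j\lesssim\int_{A'}H(\nabla\Pi w_j)+\tau_{j-1}$, which holds by \eqref{interp} and Lemma~\ref{L:scales}(a),(b).

\step{5}{Iteration.}
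Combining \eqref{upper}, \eqref{tohom} and \eqref{lower}, we get
\[
 c_0T_j\le\Delta+\delta S_j+C_\delta(D_j+E_j).
\]
We choose $\delta:=c_0(1-q)/2$ and insert \eqref{alg}. Since $q^jT_0\lesssim E_j$, this gives
\[
 S_j\le\kappa S_{j-1}+c_1\Delta+CE_j,\qquad\kappa:=\frac{C_\delta+c_0q}{C_\delta+c_0-\delta}<1,\qquad c_1:=\frac1{C_\delta+c_0-\delta}.
\]
The same inequality holds at all indices $1,\dots,j$. Hence
\[
 S_j\le\kappa^jS_0+c_1\Delta\sum_{i=0}^{j-1}\kappa^i+C\sum_{i=1}^j\kappa^{j-i}E_i .
\]
The claim follows for any $\beta\in(0,\beta')$ with $2^{-\beta}>\kappa$.
\end{proof}

\section{Multi-cell formula, Proof of Theorem~\ref{T:cell}}\label{S:cell}

We use case (D) with $A=Y$, $u_0(x)=Fx$, $\gamma=1$, $\cL=0$ and $\e=1/n$, $n\in\N$. Then \eqref{stab} is the $\lambda$-stability of $F$, and $\inf\I_\e=\nu(nY,F)$. By Lemma~\ref{L:conc} and the definition of $W_\ho$, we have $\E|\Delta|\to0$ as $n\to\infty$. No rate is needed here, because we keep $j$ fixed while $n\to\infty$.

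\step{1}{Proof of (a).}
We cut once more. Now $\Gamma_z$ is the union of the faces of $\mathcal G_j$, which satisfies \eqref{thin}. Set $\tilde u:=u+v_z-\eta w_j$. By \eqref{cut1}, $\tilde u-Fx\in W^{1,p}_0(Q)$ for all $Q\in\mathcal G_j$ with $Q\subset A_{4s_j}$. By Lemma~\ref{L:scales}(b),
\[
 |\nabla(\eta w_j)|(x)\lesssim(|\xi_j|+a_j)(x')\qquad\text{whenever }|x-x'|\le s_j.
\]
Also $\int H(|\xi_j|+a_j)\lesssim T_{j-1}\lesssim S_j$ and $D_j\le S_{j-1}\lesssim S_j$. So Lemmas~\ref{L:cost} and~\ref{L:cut} give
\[
 \Big\langle\sum_{Q\in\mathcal G_j,\ Q\subset A_{4s_j}}|Q|\,\nu(Q/\e,F)\Big\rangle-Cr_j\le\langle\I_\e(\tilde u)\rangle\le\nu(nY,F)+C(S_j+q^j+g).
\]
We bound $S_j$ by Proposition~\ref{P:decay} and let $g\to0$. The resulting inequality no longer involves $u$. Taking expectations and letting $n\to\infty$, we obtain
\[
 \E\,\nu(2^jY,F)\le W_\ho(F)+C2^{-\beta j}.
\]
For $k\ge4$ choose $2^j\in(\frac12\sqrt k,\sqrt k]$ and fill $kY$, up to a fraction $Ck^{-1/2}$, with lattice cubes of side $2^j$. By subadditivity, $0\le\E\,\nu(kY,F)-W_\ho(F)\lesssim k^{-\beta/2}$. Together with Lemma~\ref{L:conc} this proves (a). The case $k<4$ is trivial.

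\step{2}{Proof of (b).}
Choose measurably, from a countable dense set, a function $\varphi_n\in W_0^{1,p}(nY)$ that attains $\nu(nY,F)$ up to $1/n$. Extend it by zero, and let $w:=\e\varphi_n(\cdot/\e)$. The group $\Z^d$ acts on the Polish space $\mathbb X:=\{\phi\in L^p_{\rm loc}(\R^d):\int_Y\phi=0\}$ by $\vartheta_z\phi:=\phi(\cdot+z)-\int_{z+Y}\phi$. Let $\mu_n$ be the law of $(\vartheta_z\omega,\vartheta_z\varphi_n(\omega))$ on $\Omega\times\mathbb X$, where $z$ is independent of $\omega$ and uniform in $\{0,\dots,n-1\}^d$.

The first marginal of $\mu_n$ is $\PP$. The $\mu_n$-expectation of $\int_{y+Y}|\nabla\phi|^p$ is bounded uniformly in $n$ and $y\in\Z^d$. So the second marginals are tight, by Rellich's theorem. Let $\mu$ be a limit in the sense of Lemma~\ref{L:young}. It is $\Z^d$-invariant, because a unit shift changes $\mu_n$ by at most $2/n$ in total variation.

For $R=2^j$, Poincar\'e's inequality for $w_j$ and Lemma~\ref{L:scales}(c) give
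\[
 R^{-p}\,\E_{\mu_n}\inf_c\fint_{RY}|\phi-c|^p\lesssim\E\int_{\R^d}\big(|\xi_j|^p+r_j^{-p}|w_0-w_j|^p\big)\lesssim\E S_j .
\]
By Proposition~\ref{P:decay}, $\limsup_n\E S_j\lesssim R^{-\beta}$. This proves the growth bound under $\mu$ for dyadic $R$, and hence for all $R\ge1$.

Extend $\phi\mapsto\int_YW(y,F+\nabla\phi)$ by $+\infty$ outside $W^{1,p}(Y)$. By quasiconvexity and (W1), it is lower semicontinuous on $\mathbb X$ \cite{AF84}. Its $\mu_n$-expectation tends to $W_\ho(F)$, so
\[
 e:=\E_\mu\int_YW(y,F+\nabla\phi)\le W_\ho(F).
\]
Conversely, test $\nu(RY,F)$ with $\zeta(\phi-c)$, where $\zeta$ cuts off in a boundary layer of width $h\in\N$. By stationarity and the growth bound,
\[
 W_\ho(F)\le e+Ch/R+Ch^{-p}R^{p-\beta}.
\]
We take $h=\lceil R^{1-\beta/(2p)}\rceil$ and let $R\to\infty$ to get $e=W_\ho(F)$.\qed

\section{Homogenization error}\label{S:error}

\subsection{Proof of Theorem~\ref{T:error}}

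We prove \eqref{err1} and \eqref{err2} in both cases (D) and (N), under the stability assumptions of Section~\ref{S:decay}. In case (N), $\|w\|_{L^2}$ is replaced by $\inf_c\|w-c\|_{L^2}$. By Lemma~\ref{L:apriori}(a), and since $|\Delta|\lesssim1$, we may assume $g\le1$ and $\e\le\frac14$.

\step{1}{Upper bound for the energy.}
Every matrix $\nabla u_0(x_0)$ with $x_0\in A$ is $\lambda$-stable. In case (N) this follows by integrating \eqref{stabN}. In case (D), test \eqref{stab} with $u_0+r\varphi(\frac{\cdot-x_0}r)$, where $\varphi\in C_c^\infty(Y)$. Divide by $r^d$ and let $r\to0$. The contribution of $\cL$ is $O(r)$.

Let $k:=\lfloor\e^{-1/2}\rfloor$. Consider the cubes $Q=\e k(n+Y)\subset A$, $n\in\Z^d$, and let $F_Q$ be the value of $\nabla u_0$ at the center of $Q$. In each $Q$ we add to $u_0$ a rescaled almost minimizer for $\nu(Q/\e,F_Q)$. The added function has $L^1(A)$-norm $\lesssim\e k$. By \eqref{lip},
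\[
 \Delta_+\le\sum_Q|Q|\,\big|\nu(Q/\e,F_Q)-W_\ho(F_Q)\big|+C\e^{\gamma/2}.
\]
Theorem~\ref{T:cell}(a) now gives $\|\Delta_+\|_{\psi_2}\lesssim\e^{\alpha}$ for some $\alpha>0$.

\step{2}{Conclusion.}
Choose $j\ge1$ with $\frac12\sqrt\e<r_j\le\sqrt\e$. After decreasing $\alpha$, Proposition~\ref{P:decay} and Step~1 yield
\[
 S_j+|\Delta|\le\mathcal X_\e\e^\alpha+Cg,\qquad\|\mathcal X_\e\|_{\psi_2}\lesssim1.
\]
Letting $g\to0$ gives \eqref{err1}. It remains to bound the left-hand side of \eqref{err2} by $C(S_j+\e)$.

A translation by at most $r_i$ changes the kernel of $(\cdot)_{\sqrt\e}$ by $\lesssim2^{i-j}$ in $L^1$. Writing $\xi_0=\xi_j+\sum_{i<j}(\xi_i-\rho_i*\xi_i)$, we therefore obtain
\[
 \|(\xi_0)_{\sqrt\e}\|_{L^2}\lesssim\sum_{i\le j}2^{i-j}T_i^{1/2}\lesssim S_j^{1/2}.
\]
In case (D), Lemma~\ref{L:scales}(c) and Poincar\'e's inequality for the compactly supported function $w_j$ give $\|w\|_{L^2}\lesssim r_j+T_j^{1/2}$. In case (N), Ne\v cas' inequality and $\|\xi_i-\xi_{i+1}\|_{H^{-1}(\R^d)}\lesssim r_i$ give
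\[
 \inf_c\|w-c\|_{L^2(A)}\lesssim\|\nabla w\|_{H^{-1}(A)}\lesssim r_j+T_j^{1/2}.
\]

\step{3}{The converse.}
Assume \eqref{err2} and take $\e=2^{-n}$. Almost surely $\mathcal X_\e\e^\alpha\to0$. Also, almost surely $\I_\e$ $\Gamma$-converges to $\I_\ho$ on $\mathcal A$, and the infima converge \cite{Mu87,MM94}. Let $v\in\mathcal A$, and let $u_\e\rightharpoonup v$ be a recovery sequence. Then $(\nabla u_\e-\nabla u_0)_{\sqrt\e}\rightharpoonup\nabla v-\nabla u_0$ in $L^2(A)$. So \eqref{err2} implies
\[
 \|\nabla v-\nabla u_0\|_{L^2}^2\le C\big(\I_\ho(v)-\min_{\mathcal A}\I_\ho\big).
\]
Taking $v$ to be a minimizer shows that $u_0$ is one, and \eqref{stab} follows.\qed

\subsection{Proof of Theorem~\ref{T:load}}

The function $f:=W_\ho-P$ is continuous and $p$-coercive. So its Legendre transform $f^*$ is finite and convex. By Alexandrov's theorem, $f^*$ is twice differentiable at almost every $\Sigma$. Fix such a $\Sigma$ and set $F:=Df^*(\Sigma)$. There is $\Lambda\geq1$ with
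\[
 f^*(\Sigma+X)\le f^*(\Sigma)+F\cdot X+\Lambda|X|^2\qquad\text{for }|X|\le1.
\]
Since $f(G)\ge(\Sigma+X)\cdot G-f^*(\Sigma+X)$, it follows that
\[
 f(G)-\Sigma\cdot G+f^*(\Sigma)\ge\sup_{|X|\le1}\big(X\cdot(G-F)-\Lambda|X|^2\big)\ge\frac1{4\Lambda}\min\{|G-F|^2,1\}.
\]
The left-hand side attains its minimum value $0$, and it can do so only at $G=F$. By coercivity, it is therefore at least $\lambda|G-F|^2$ for some $\lambda>0$.

The density $W(y,G)-\Sigma\cdot G-P(G)$ satisfies Assumption~\ref{A} with a larger $K$. As the subtracted terms are null Lagrangians, its homogenized density is $f(G)-\Sigma\cdot G$. We have just verified \eqref{stabN} for it. Integrating \eqref{stabN} shows that $F$ is $\lambda$-stable for $W_\ho$. The error estimates are case (N) of the previous subsection.\qed

\section{Small strains, Proof of Theorem~\ref{T:small}}\label{S:small}

Let $\mathbb L(y):=D^2W(y,\Id)$ and
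\[
 \mathbb L_\ho[G,G]:=\inf_{k\in\N}\E\inf_{\psi\in H^1_0(kY)}\fint_{kY}\mathbb L[G+\nabla\psi,G+\nabla\psi].
\]
We use the theorem of M\"uller and Neukamm \cite{MN11} and of Gloria and Neukamm \cite{GN11} that, under our hypotheses,
\begin{equation}\label{commute}
 W_\ho(\Id+X)=\tfrac12\mathbb L_\ho[X,X]+o(|X|^2).
\end{equation}
The stationary ergodic setting of \cite{GN11} is obtained by translating $W$ by a uniform random vector in $Y$. We supplement \eqref{commute} by a sharp upper bound on $D^2W_\ho$ near $\Id$, and then use a contact set argument of Alexandrov--Bakelman--Pucci type.

\step{1}{$W_\ho$ is locally $C^{1,1}$.}
This argument is from \cite{BKK00}. By (W2), for every $F$ there is a matrix $\Sigma$ such that
\[
 h(G):=W_\ho(F+G)-W_\ho(F)-\Sigma\cdot G\le C|G|^2\qquad\text{for }|G|\le1,
\]
with $C$ locally uniform in $F$. The function $h$ is quasiconvex, hence separately convex, and $h(0)=0$. So the sum of $h$ over all sign changes of the entries of $G$ is non-negative. This gives $h(G)\ge-2^{d^2}C|G|^2$, and the claim follows.

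\step{2}{A null Lagrangian.}
We use a variant of the device of \cite{FT02,CDKM06,NS18} that does not need $p\ge d$. The quadratic form $N(X):=(\tr X)^2-\tr(X^2)$ is a null Lagrangian.

Let $X=R-\Id$ with $R\in\SO$. The non-zero eigenvalues of $\sym X$ are negative and occur in pairs, so $(\tr X)^2\ge2|\sym X|^2$. Since $\tr(X^2)=2|\sym X|^2-|X|^2$, we get $N(X)\ge|X|^2$. For general $X$, comparison with the nearest rotation gives $N(X)\ge\frac14|X|^2-C\dist^2(\Id+X,\SO)$. Hence there are $\mu,\lambda>0$, depending only on $d$ and $K$, with
\begin{equation}\label{null}
 W(y,\Id+X)+\mu N(X)\ge2\lambda|X|^2 .
\end{equation}
By (W1), the left-hand side is then also at least $cH(X)$. Integrating \eqref{null} and using Jensen's inequality, we find
\[
 f(X):=W_\ho(\Id+X)+\mu N(X)-\lambda|X|^2\ge\lambda|X|^2.
\]
By \eqref{commute}, $f(X)=\frac12\mathbb BX\cdot X+o(|X|^2)$ with $\mathbb B$ symmetric and positive definite. Define the contact set
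\[
 \mathcal C:=\{X:f(X')\ge f(X)+Df(X)[X'-X]\text{ for all }X'\}.
\]
Integrating this inequality with $X'=X+\nabla\varphi$ shows that $\Id+X$ is $\lambda$-stable for every $X\in\mathcal C$.

\step{3}{Upper bound on the Hessian.}
We claim that, for every $G$,
\begin{equation}\label{hess}
 \operatorname*{ess\,lim\,sup}_{X\to0}D^2f(X)[G,G]\le\mathbb BG\cdot G .
\end{equation}
Fix $\delta>0$. By density and dominated convergence, there are $k\in\N$ and a random $\psi\in C_c^\infty(kY)$ taking finitely many values such that
\[
 \E\fint_{kY}\mathbb L[G+\nabla\psi,G+\nabla\psi]\le\mathbb L_\ho[G,G]+\delta.
\]
For $n\in k\N$, we glue the functions $\psi(\vartheta_z\omega,\cdot-z)$, $z\in k\Z^d$, to obtain $\psi_n\in C_c^\infty(nY)$. The field $B:=G+\nabla\psi_n$ satisfies $|B|\le\Lambda$, with $\Lambda$ independent of $n$ and $\omega$.

Let $|X|<1/K$. Let $\varphi_n$ attain $\nu(nY,\Id+X)$ up to $1/n$, and set $\Xi:=X+\nabla\varphi_n$. By Step~2,
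\[
 \limsup_{n\to\infty}\E\fint_{nY}H(\Xi)\lesssim W_\ho(\Id+X)+\mu N(X)\lesssim|X|^2 .
\]
For $0<t\Lambda<\frac1{2K}$ we have, pointwise,
\[
 \sum_\pm W(y,\Id+\Xi\pm tB)-2W(y,\Id+\Xi)\le t^2\,\mathbb L[B,B]+Ct^2\Lambda^2\big(|\Xi|+|\Xi|^p+t\Lambda\big).
\]
This follows from the $C^3$-bound where $|\Xi|\le\frac1{2K}$, and from (W2) and $\mathbb L\ge0$ elsewhere. We integrate, take expectations and let $n\to\infty$:
\[
 \sum_\pm W_\ho(\Id+X\pm tG)-2W_\ho(\Id+X)\le t^2\Big(\mathbb L_\ho[G,G]+\delta+C\Lambda^2(|X|+t\Lambda)\Big).
\]
Letting $t\to0$, then $X\to0$, and then $\delta\to0$ proves \eqref{hess}.

\step{4}{Density of the contact set.}
Let $B_r:=\{|X|<r\}$. Every minimizer of $X\mapsto f(X)-\Sigma\cdot X$ lies in $\mathcal C$ and satisfies $Df(X)=\Sigma$ and $|X|\le|\Sigma|/\lambda$. By the expansion of $f$, it equals $\mathbb B^{-1}\Sigma+o(|\Sigma|)$. Hence, as $r\to0$,
\[
 Df(\mathcal C\cap B_r)\supset\mathbb B\,B_{(1-o(1))r}.
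\]
At almost every point of $\mathcal C\cap B_r$ we have $D^2f\ge0$. Applying \eqref{hess} to a $\mathbb B$-orthonormal basis gives $\tr(\mathbb B^{-1}D^2f)\le d^2+o(1)$ there. By the inequality of arithmetic and geometric means, $\det D^2f\le(1+o(1))\det\mathbb B$. The area formula for the Lipschitz map $Df$ now gives $|\mathcal C\cap B_r|\ge(1-o(1))|B_r|$.

The set of $\lambda$-stable matrices is closed. By frame indifference it is invariant under left multiplication by rotations. Finally, $U_r$ is covered by balls of radius $2r$ that are centered on $\SO$ and have total volume $\lesssim|U_r|$. The theorem follows.\qed

\section{Examples, Proof of Proposition~\ref{P:ex}}\label{S:ex}

Both densities have the form $W(y,F)=\dist^2(F,\mathcal K(y))$ with uniformly bounded compact sets $\mathcal K(y)$. They satisfy (W1) and (W2) with $p=2$, because $W(y,F)-|F|^2$ is concave. We use the following form of Korn's inequality, obtained by rotating $v$ through a right angle: on a rectangle $Q$, for $v:Q\to\R^2$,
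\begin{equation}\label{korn}
 \inf_{t\in\R}\int_Q|\nabla v-t\,\Id|^2\le C_Q\int_Q\dist^2(\nabla v,\R\,\Id).
\end{equation}
Below, $\Lambda$ is a large absolute constant.

\step{1}{The composite for (a).}
Let $\mathcal T=\{M_1,\dots,M_4\}=\{\pm\operatorname{diag}(1,3),\pm\operatorname{diag}(3,-1)\}$ be the Tartar square. Either diagonal entry of a matrix in $\mathcal T$ determines that matrix. It is classical (see \cite[Section~2]{RT22}) that
\begin{equation}\label{tartar}
 \inf_{\varphi\in C_c^\infty(Y,\R^2)}\int_Y\dist^2(\nabla\varphi,\mathcal T)=0.
\end{equation}
Divide $Y$ into four squares of side $\frac12$ with colors $1,\dots,4$, and repeat periodically. Let $m=10$ and write $u=(u^0,\dots,u^4)$ with $u^i\in\R^2$. On squares of color $i$ set
\[
 \mathcal K(y):=\big\{(M_a,G^1,\dots,G^4):\ a\in\{1,\dots,4\},\ G^i=a\,\Id,\ |G^{l}|\le\Lambda\text{ for }l\ne i\big\}.
\]
Given $\varphi\in C_c^\infty(Y,\R^2)$, let $u^0:=k\varphi(\cdot/k)$, extended $kY$-periodically. For each small square $Q$ with center $y_Q$, let $M_{a(Q)}$ be a nearest matrix to $\nabla u^0(y_Q)$, chosen periodically. Let $\zeta_Q$ be a cut-off function between $Q$ and $2Q$, and set
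\[
 u^i:=\sum_{Q\text{ of color }i}a(Q)\,\zeta_Q\,(y-y_Q).
\]
The summands have disjoint supports, so $|\nabla u^i|\le\Lambda$. Letting $k\to\infty$ and using \eqref{tartar}, we get $W_\ho(0)=0$.

\step{2}{The lower bound in (a).}
Let $u$ be $kY$-periodic and $E:=\fint_{kY}W(y,\nabla u)$. Write $\|v\|^2:=\fint_{kY}|v|^2$. Let $a(y)$ be the index of a nearest point to $\nabla u(y)$ in $\mathcal K(y)$. On a small square $Q$ of color $i$, \eqref{korn} applied to $u^i$ gives $t\in\R$ with $\int_Q|a(y)-t|^2\lesssim\int_QW$. We may replace $t$ by a nearest index. Hence there is a periodic $\mathcal T$-valued field $\chi$, constant on the small squares, with
\[
 \|\nabla u^0-\chi\|\lesssim\sqrt E .
\]
Set $\osc(r):=\sup_{|h|\le r}\|\chi(\cdot+h)-\chi\|$. Then $\osc(r)\lesssim\sqrt r$.

Let $v$ be the first component of $u^0$. For $r>0$ and $h\in\R$,
\[
 \big\|r^{-1}\big(v(\cdot+re_1)-v\big)-\chi_{11}\big\|\lesssim\sqrt E+\osc(r),\qquad\|v(\cdot+he_2)-v\|\lesssim|h|\sqrt E .
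\]
Since $\chi_{11}$ determines $\chi$, it follows that $\|\chi(\cdot+he_2)-\chi\|\lesssim\osc(r)+(1+|h|/r)\sqrt E$. The second component of $u^0$ gives the same bound in direction $e_1$. So there is $C_2\ge2$ with
\[
 \osc(Lr)\le C_2\big(\osc(r)+L\sqrt E\big)\qquad\text{for all }L\ge1 .
\]
We iterate this $n$ times, starting from $r=1/k$, with $L=k^{2/n}$. On the other hand, $|\chi|=\sqrt{10}$ and $|\fint\chi|\lesssim\sqrt E$, so $\osc(k)\ge\|\chi-\fint\chi\|\ge\sqrt{10}-C\sqrt E$. Therefore
\[
 1\lesssim C_2^n\big(k^{-1/2}+k^{2/n}\sqrt E\big).
\]
The choice $n=\lceil\sqrt{\log k}\,\rceil$ proves (a).

\step{3}{Proof of (b).}
Let $m=4$, $Q_1:=(0,\frac35)\times(0,\frac12)$ and $Q_2:=Q_1+\frac12e_1$. Let $\mathcal K(y)$ consist of the pairs $(G^1,G^2)$ of $2\times2$ matrices with $|G^i|\le\Lambda$ such that, with $y$ taken modulo $\Z^2$,
\[
 G^i\in\{\pm\Id\}\text{ on }Q_i,\qquad G^1=G^2\text{ on }Q_1\cap Q_2,\qquad G^1=-G^2\text{ on }(Q_1+e_1)\cap Q_2 .
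\]
Cutting off as in Step~1, we find a $2Y$-periodic map with $\nabla u^i=(-1)^{z_1}\Id$ on $Q_i+z$ and zero energy. Thus $W_\ho(0)=0$.

If $\nabla u$ is $Y$-periodic, then \eqref{korn} gives $t_1,t_2\in\R$ with
\[
 (|t_1|-1)^2+(t_1-t_2)^2+(t_1+t_2)^2\lesssim\int_YW(y,\nabla u).
\]
Hence $\inf W_\ho^{(1)}>0$. Now apply Theorem~\ref{T:load} with $P=0$ and a sufficiently small $\Sigma$. The resulting stable strain $F$ satisfies $W_\ho(F)\le\Sigma\cdot F$. By (W1), $|F|\lesssim1$, and so $W_\ho(F)\le C|\Sigma|<\inf W^{(1)}_\ho$.\qed

\appendix
\section{Appendix}

We state two known results in the form in which they were used.

\begin{lemma}[Lipschitz truncation]\label{L:trunc}
Let $A$ be a bounded Lipschitz domain, and let $\cV$ be $W^{1,p}(A)$ or $W^{1,p}_0(A)$. There is $C_1\geq1$ such that for all $w\in\cV$ and $t>0$ there is a Lipschitz function $w^t\in\cV$ with
\[
 |\nabla w^t|\le C_1t,\qquad|\{w^t\ne w\}|\le\frac{C_1}t\int_{\{|\nabla w|>t\}}|\nabla w| .
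\]
\end{lemma}

For $W^{1,p}(A)$ see \cite[Proposition~A.1]{FJM02}. For $W_0^{1,p}(A)$, the zero extension of $w$ is $Ct$-Lipschitz on the union of $\R^d\setminus A$ and the set where the maximal function of $|\nabla w|$ is at most $2t$; see \cite{DKS13}. The measure bound is then the weak-type estimate for the maximal function.

\begin{lemma}[Compactness of Young measures, {\cite{Va90}}]\label{L:young}
Let $\mathbb X$ be a Polish space. Let $\mu_n$ be probability measures on $\Omega\times\mathbb X$ with first marginal $\PP$ and tight second marginals. Then there are a subsequence and a probability measure $\mu$ with first marginal $\PP$ such that
\[
 \int h\,d\mu\le\liminf_{n\to\infty}\int h\,d\mu_n
\]
for every measurable $h$ that is bounded below and lower semicontinuous in its second variable.
\end{lemma}

\end{document}
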